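# Optimal Shortcuts and Reachability Oracles for Planar and Minor-Free Digraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Thorup [CPC'95] showed that $O(n)$ shortcuts reduce the diameter of any $n$-vertex planar digraph to $O(\alpha(n)\log^2 n)$, where $\alpha$ is the inverse Ackermann function. We improve the diameter to $O(\alpha(n))$, which is optimal already for a directed path. The bound holds for all digraphs excluding a fixed minor. For constant diameter, we remove a factor $\log n$ from the size bounds of Bhattacharyya et al. [SICOMP'12], at the price of a constant factor in the diameter.

We also construct a reachability oracle for minor-free digraphs with linear space and constant query time. Holm, Rotenberg and Thorup [FOCS'15] achieved these bounds for planar digraphs.

Both results build on the idea of Filtser and Le [FOCS'22] of crossing a recursive path separator decomposition through a low-hop emulator. Our main tool is an emulator that stays sparse when its nodes carry arbitrary weights.

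## 1 Introduction

A *shortcut* of a digraph $G$ is a pair $(u,v)$ such that $u$ reaches $v$. A set of shortcuts has *diameter* at most $d$ if, after adding it to $G$, every reachable pair is joined by a path of at most $d$ arcs. Small shortcut sets, also studied as transitive-closure spanners, are used in parallel reachability, property testing and access control [BGJRW12].

The trade-off between size and diameter is understood for paths and rooted trees [Yao82, AS87, Cha87]. It is governed by the functions
$$\lambda_1(n)=\lceil\log n\rceil,\qquad \lambda_2(n)=\log^* n,\qquad \lambda_3(n)=\log^{**}n,\quad\dots$$
On a directed path, diameter $2k$ requires $\Omega(n\lambda_k(n))$ shortcuts for fixed $k$, and $O(n)$ shortcuts leave diameter $\Omega(\alpha(n))$. Both bounds are attained. In general digraphs, linearly many shortcuts may leave a polynomial diameter [Hes03].

Chazelle [Cha87] suggested extending the results on trees to planar graphs. Thorup [Tho95] obtained diameter $O(\alpha(n)\log^2 n)$ with linearly many shortcuts. Bhattacharyya et al. [BGJRW12] obtained diameter $O(k)$ with $O(n\log n\cdot\lambda_k(n))$ shortcuts, for all minor-free digraphs. Both constructions recurse on separators and pay for the logarithmic depth, one in the diameter and the other in the size. To our knowledge, the following has remained open.

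> **Question 1.** Do planar digraphs, and more generally minor-free digraphs, admit $O(n)$ shortcuts of diameter $O(\alpha(n))$?

The same depth appears in *reachability oracles*, which are data structures that decide whether a given vertex reaches another. Thorup's planar oracle [Tho04] uses $O(n\log n)$ words. Holm, Rotenberg and Thorup [HRT15] reduced this to $O(n)$ words with constant query time, by an argument tailored to the plane. The same bounds are known for bounded treewidth [CIP16]. We are not aware of such an oracle for all proper minor-closed classes.

> **Question 2.** Do minor-free digraphs admit reachability oracles with linear space and constant query time?

### 1.1 Our Results

We answer both questions positively. Table 1 compares the bounds.

**Theorem 1 (Shortcutting Minor-Free Digraphs).** *For every $k\ge1$, every $n$-vertex $K_r$-minor-free digraph has a set of $O_r(n\lambda_k(n))$ shortcuts of diameter $O_r(k)$. In particular, it has $O_r(n)$ shortcuts of diameter $O_r(\alpha(n))$.*

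By the lower bounds for paths, the entire trade-off is optimal up to constant factors in the size and the diameter.

**Theorem 2 (Reachability Oracles for Minor-Free Digraphs).** *Every $n$-vertex $K_r$-minor-free digraph has a reachability oracle of $O_r(n)$ words with worst-case query time $O_r(1)$.*

The space is optimal, since the reachability relation of a directed path on labelled vertices determines a permutation. Both constructions take polynomial time for fixed $r$.

| Family | Shortcuts | Diameter | Ref. |
|---|---|---|---|
| Paths, rooted trees | $O(n)$ | $\Theta(\alpha(n))$ | [AS87, Cha87] |
| Planar | $O(n)$ | $O(\alpha(n)\log^2n)$ | [Tho95] |
| $K_r$-minor-free | $O_r(n\log n\cdot\lambda_k(n))$ | $O(k)$ | [BGJRW12] |
| $K_r$-minor-free | $O_r(n\lambda_k(n))$ | $O_r(k)$ | Theorem 1 |
| $K_r$-minor-free | $O_r(n)$ | $O_r(\alpha(n))$ | Theorem 1 |

| Family | Oracle space | Query time | Ref. |
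|---|---|---|---|
| Planar | $O(n)$ | $O(1)$ | [HRT15] |
| Bounded treewidth | $O(n)$ | $O(1)$ | [CIP16] |
| $K_r$-minor-free | $O_r(n)$ | $O_r(1)$ | Theorem 2 |

*Table 1: Previous and new bounds for shortcuts (top) and reachability oracles (bottom).*

### 1.2 Techniques

Filtser and Le [FL22] decompose an undirected planar graph by shortest path separators and build a low-hop emulator of the decomposition tree. They connect the portals of two separators whenever the emulator joins their nodes. A path then pays for the hops of the emulator rather than for the depth of the tree.

We bring this idea to digraphs. A directed separator path cannot be represented by a few portals, because the exact point of entry matters. Instead, each vertex points to the first vertex it reaches on the path, as in [Tho04]. An emulator edge therefore costs one pointer for *every vertex* at its tail, and different nodes hold very different numbers of vertices. The following emulator accounts for this. A *link* is a pair $j\to i$ of integers with $j>i$.

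**Theorem 3 (Emulator for Weighted Levels).** *Let at most $n$ consecutive integers, called levels, have weights $w_j\ge0$ of total $W$. For every $k\ge0$ there is a set of links between levels such that any two levels $j>i$ are joined by a sequence of at most $4k+1$ links, and*
$$\sum_{\text{links }j\to i}w_j\le(2\lambda_k(n)+1)\,W.$$

The proof follows the recursion of Alon and Schieber [AS87], always choosing the lightest residue class as its separators.

**Shortcuts for planar digraphs.** Theorem 3 helps only if each separator belongs to a single level, whereas a separator path may remain on the boundary for many levels of a recursion. We therefore partition the vertices into parts, each covered by a few directed paths, so that the quotient has bounded treewidth. In a breadth-first layering of a chordal completion of the quotient, each separator lies in one layer. We jump to the lowest layer visited by a path, and recurse inside that layer, whose treewidth is smaller.

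**Oracles for planar digraphs.** A two-hop emulator of a decomposition of depth $O(\log n)$ leaves only $O(\sqrt{\log n})$ pointers per vertex. We encode each of them in $O(\log\log n)$ bits, by recording where its path leaves a small neighborhood. All pointers of a vertex then fit in $O(1)$ words.

**Extension to minor-free digraphs.** Starting the construction at the vortices handles nearly embeddable graphs. One more use of Theorem 3 crosses the tree of clique-sums.

### 1.3 Related Work

Le, Milenković, Solomon and Than [LMST25] showed that the hop bound and the treewidth of the emulator of [FL22] cannot be improved together, and studied arboricity as a weaker sparsity measure. Theorem 3 relaxes treewidth in the same spirit. Partitions with a quotient of bounded treewidth come from product structure theory [DJMMUW20], and we use the version of Illingworth, Scott and Wood [ISW24]. Layerings of chordal graphs were used for graph layouts in [DMW05]. Short local names for vertices are a standard device for compact data structures on separable graphs [BBK03].

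## 2 Preliminaries

Undirected notions, such as minors and treewidth, refer to the underlying graph of a digraph. Subscripts in $O(\cdot)$ list the parameters on which the constant depends. We use the word RAM with words of $\Theta(\log n)$ bits, where $n\ge2$ is the number of vertices of the input. Lowest common ancestors and level ancestors in a tree can be found in constant time with linear space [HT84, BF04].

We write $u\preceq_D v$ if $D$ has a possibly trivial directed path from $u$ to $v$, and omit $D$ when it is clear. A *chain* is a sequence of distinct vertices, each reaching the next. A subsequence of a chain is a chain. The *quotient* of a graph by a vertex partition has the parts as its nodes, two being adjacent if an edge joins them. A *root path* in a rooted forest joins a vertex to its root.

Let $\lambda_0(n)=\lceil n/2\rceil$. For $k\ge1$, let $\lambda_k(n)$ be the number of applications of $\lambda_{k-1}$ that bring $n$ down to at most $1$. For $n\ge2$ we have $1\le\lambda_k(n)<n$, and
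$$\lambda_k(n)=1+\lambda_k(\lambda_{k-1}(n))\qquad(k\ge1).\tag{1}$$
Set $\alpha(n)=\min\{k\ge1:\lambda_k(n)\le3\}$. Throughout, $\Lambda=2\lambda_k(n)+1$.

We use four known facts.

**Lemma 1 ([Epp00, DMW17]).** *Let $T$ be a rooted spanning tree of a connected graph of Euler genus at most $g$. The graph has a tree decomposition in which each bag is contained in the union of at most $2g+3$ root paths of $T$.*

This is the tree–cotree construction. The cited papers apply it to a breadth-first tree, but use that choice only afterwards, to bound how the bags meet the layers.

**Lemma 2 ([RS86]).** *Given a tree decomposition of a graph and a family of connected vertex sets, either $t$ members are pairwise disjoint, or the union of at most $t-1$ bags meets every member.*

**Lemma 3 ([BH98]).** *An $m$-vertex graph of treewidth at most $t$ has a rooted tree decomposition with $O(m)$ nodes, depth $O(\log m)$ and width at most $3t+2$.*

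**Lemma 4 ([AST90, LT80]).** *An $m$-vertex $K_t$-minor-free graph has $O_t(m)$ edges. For every $s\ge1$, it has $O_t(m/\sqrt s)$ vertices whose removal leaves components of at most $s$ vertices.*

## 3 Low-Hop Emulators for Weighted Levels (Proof of Theorem 3)

The *cost* of a set of links is the sum in Theorem 3. We begin with a slightly different trade-off.

**Claim 1.** *There is a set of links of cost at most $(2k+2)\lambda_k(n)W$ that joins any two levels in at most $2k+1$ hops.*

*Proof.* We induct on $k$ and then on $n$. For $n=1$ no link is needed. For $k=0$ take all links, at cost at most $(n-1)W\le2\lambda_0(n)W$.

Otherwise let $\ell=\lambda_{k-1}(n)$. Mark the lightest residue class modulo $\ell$, which has weight at most $W/\ell$. Add the following links.

1. Link each unmarked level to the nearest smaller marked level, if there is one. This costs at most $W$.
2. Link each marked level to the $\ell-1$ levels preceding it. This costs at most $W$.
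3. Apply the claim for $k-1$ to the sequence of marked levels. This costs at most $2k\lambda_{k-1}(n)\cdot W/\ell=2kW$.
4. Apply the claim for $k$ to every maximal run of unmarked levels. A run has fewer than $\ell$ levels, so this costs at most $(2k+2)\lambda_k(\ell)W$ in total.

By (1), the total cost is at most $(2k+2)\lambda_k(n)W$.

Let $j>i$. If $[i,j]$ contains no marked level, Step 4 joins $j$ to $i$. Otherwise, go from $j$ to the largest marked level of $[i,j]$, then to the smallest one, and then to $i$. This takes at most $1+(2k-1)+1$ hops. ∎

*Proof of Theorem 3.* Link every level to its predecessor, at cost at most $W$. Apply Claim 1 to the lightest residue class modulo $k+1$, at cost at most $2\lambda_k(n)W$.

If $[i,j]$ avoids this class, then $j-i<k$ and predecessor links suffice. Otherwise, $j$ is joined to $i$ by at most $k$ predecessor links, then $2k+1$ links within the class, and then $k$ more predecessor links. ∎

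## 4 Shortcuts and Oracles for Planar Digraphs

We state the lemmas of this section in the generality needed in Section 6.

**Definition 1 (Chain partition).** A *$(t,c)$-chain partition* of a digraph $D$ is a partition of $V(D)$ whose quotient has treewidth at most $t$, together with a partition of each part into at most $c$ chains of $D$.

**Definition 2 (Windows).** A digraph $D$ is *$(t,c)$-windowed* if it has a family of induced subdigraphs, called *windows*, such that:

1. every vertex lies in at most three windows;
2. every directed path of $D$ lies in some window;
3. every window is $K_t$-minor-free and has a $(t,c)$-chain partition.

### 4.1 Constructing the Windows

The first step is a variant of Thorup's layering [Tho04].

**Lemma 5.** *Let $F$ be a connected graph, let $D$ be a digraph on $V(F)$ whose arcs join neighbors in $F$, and let $\emptyset\ne R\subseteq V(F)$. There are a partition of $V(F)$ into layers $L_0=R,L_1,L_2,\dots$ and a spanning forest of $F$ with root set $R$ such that:*

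*(a) every directed path of $D$ lies in three consecutive layers;*

*(b) for $i\ge1$, every root path meets $L_i$ in a chain of $D[L_i]$.*

*Proof.* Given $L_0,\dots,L_{i-1}$, let $D_i$ be the subdigraph induced by the remaining vertices. Let $N_i$ consist of the remaining vertices with an $F$-neighbor in $L_{i-1}$. For odd $i$, let $L_i$ be the set reachable from $N_i$ in $D_i$. For even $i$, let it be the set that reaches $N_i$ in $D_i$. Every edge of $F$ then joins equal or consecutive layers.

Give each vertex of $N_i$ a parent in $L_{i-1}$. Attach the rest of $L_i$ by a forest directed away from $N_i$ for odd $i$, and towards $N_i$ for even $i$. This gives (b).

For (a), let $i$ be the smallest index of a layer visited by a directed path $P$. Suppose that $P$ visits a vertex $v$ beyond $L_{i+2}$. If $P$ visits $L_i$ before $v$, let $j$ be the odd member of $\{i+1,i+2\}$. Consider the last visit of $P$ to $L_{j-1}$ before $v$. The next vertex lies in $N_j$, and from there $P$ stays in $D_j$ until $v$. Hence $v\in L_j$, a contradiction. If $P$ visits $L_i$ after $v$, argue symmetrically with the even member. ∎

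The next lemma is due to Illingworth, Scott and Wood [ISW24]. We give a proof in the form that we need.

**Lemma 6.** *Let a $K_t$-minor-free graph be given with a tree decomposition. It has a vertex partition whose quotient has treewidth at most $t$ and whose parts each lie in the union of at most $t$ bags.*

*Proof.* We create the parts recursively. A call receives a connected set $C$ of unassigned vertices and pairs $(U_1,Y_1),\dots,(U_p,Y_p)$ with $p\le t$, satisfying the following invariant:

- the $U_i$ are connected, pairwise disjoint, and disjoint from $C$;
- each $Y_i$ is an existing part;
- $N(C)\subseteq\bigcup_iU_i$, and $N(C)\cap U_i\subseteq Y_i$ for each $i$.

We start with each component of the graph and $p=0$. A call first discards the pairs whose $U_i$ has no neighbor in $C$. It then creates a nonempty part $Y\subseteq C$ and recurses on each component $C'$ of $C-Y$.

If $p<t$, let $Y$ be a single vertex and append the pair $(Y,Y)$.

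If $p=t$, let $\mathcal F$ be the family of connected subsets of $C$ that have a neighbor in every $U_i$. Note that $C\in\mathcal F$. Any $t$ disjoint members would give a $K_{t,t}$ minor, and hence a $K_t$ minor. By Lemma 2, some subset of $C$ contained in $t-1$ bags meets all members. Let $Y$ be a minimal such set.

A component $C'$ of $C-Y$ is not in $\mathcal F$, so it has no neighbor in some $U_i$. By minimality, each $y\in Y$ lies in a member of $\mathcal F$ that meets $Y$ only in $y$. This member contains a path $P_y$ from $y$ to a neighbor of $U_i$. If $P_y-y$ is nonempty, it lies in a component of $C-Y$ adjacent to $U_i$, which is not $C'$. For the call on $C'$, replace $(U_i,Y_i)$ by $(U_i\cup\bigcup_{y\in Y}P_y,\;Y)$. This preserves the invariant.

Give each call the bag $\{Y,Y_1,\dots,Y_p\}$. It contains every earlier part adjacent to $Y$, and every part passed to a recursive call. So these bags form a tree decomposition of the quotient, of width at most $t$. ∎

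**Lemma 7.** *Every planar digraph is $(5,45)$-windowed.*

*Proof.* Apply Lemma 5 to each component, with $R$ a single vertex. Let the windows be induced by three consecutive layers. By Lemmas 1 and 5(b), each window has a tree decomposition whose bags are covered by nine of its chains. Now apply Lemma 6 with $t=5$. ∎

### 4.2 The Shortcuts

**Lemma 8.** *Let $D$ be a digraph on $m\le n$ vertices with a $(t,c)$-chain partition. There is a set of $O_{t,c}(\Lambda m)$ shortcuts such that any $u\preceq v$ are joined by a path of at most $(2t+1)(4k+1)+1$ of them.*

*Proof.* Let $Q$ be a chordal supergraph of the quotient, on the same nodes, with treewidth at most $t$. Add to $D$ every arc $(u,v)$ such that $u\preceq v$ and the parts of $u$ and $v$ are equal or adjacent in $Q$. These arcs serve only the analysis and do not change reachability. We induct on $t$, treating each component of $Q$ separately.

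If $t=0$, there is a single part. Shortcut each of its chains by Theorem 3 with unit weights. Also add a shortcut from every vertex to the first vertex it reaches on each chain. This uses at most $(\Lambda+c)m$ shortcuts and gives at most $4k+2$ hops.

Let $t\ge1$. Take the breadth-first layers $Q_0,Q_1,\dots$ of $Q$ from any node, and let $V_i$ be the union of the parts in $Q_i$. We need two standard properties.

- *$Q[Q_i]$ has treewidth at most $t-1$.* This is clear for $i=0$. For $i\ge1$, contracting the earlier layers produces a node adjacent to all of $Q_i$.
- *The neighbors in $Q_i$ of a component of $Q[Q_{i+1}\cup Q_{i+2}\cup\cdots]$ form a clique.* Otherwise, join two nonadjacent ones by a shortest path through the component and by a shortest path through the earlier layers. This gives an induced cycle of length at least four.

For $u\in V_j$ and $i<j$, let $S(u,i)$ be the union of the parts in this clique, for the component containing the part of $u$. It consists of at most $(t+1)c$ chains. We add two kinds of shortcuts.

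1. Apply the induction hypothesis to each $D[V_i]$. The chains of its parts are chains of $D[V_i]$, thanks to the added arcs.
2. Apply Theorem 3 with $w_j=|V_j|$. Consider each link $j\to i$, each $u\in V_j$ and each chain of $S(u,i)$. Add a shortcut from $u$ to the first vertex of the chain that $u$ reaches, and a shortcut to $u$ from the last vertex of the chain that reaches $u$, whenever these vertices exist.

Step 2 adds at most $2(t+1)c\Lambda m$ shortcuts. The size bound follows by induction.

**Claim 2.** *Suppose that $D$ has a directed walk from $u$ to $a\in V_i$ whose other vertices lie in layers of index greater than $i$. Then at most $4k+1$ shortcuts lead from $u$ to a vertex $a'$ that equals or precedes $a$ on its chain.*

*Proof.* Assume $u\ne a$. Let $j_0>j_1>\dots>j_p=i$ be a sequence of at most $4k+1$ links, where $u\in V_{j_0}$. Starting from $u_0=u$, we maintain a vertex $u_s\in V_{j_s}$ that has a walk to $a$ as in the claim.

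Let $y$ be the first vertex of this walk in $V_{j_{s+1}}$. An arc changes the layer by at most one, so $y$ exists and all earlier vertices lie in layers of larger index. Hence $y\in S(u_s,j_{s+1})$. Step 2 gives a shortcut from $u_s$ to a vertex $u_{s+1}$ that equals or precedes $y$ on its chain.

If $s+1=p$, then $y=a$ and we are done. Otherwise, either $u_{s+1}=y$ or $(u_{s+1},y)$ is an arc of $D$. In both cases $u_{s+1}$ has the required walk. ∎

Now take a directed path from $u$ to $v$. Let $i$ be the smallest index of a layer it visits, and let $a$ and $b$ be its first and last vertices in $V_i$. Each excursion from $V_i$ between $a$ and $b$ leaves from and returns to the same clique of parts, so an added arc can replace it. Thus $a$ reaches $b$ in $D[V_i]$.

Claim 2 takes $u$ to a vertex $a'$ that equals or precedes $a$ on its chain. Its mirror image takes us to $v$ from a vertex $b'$ that equals or follows $b$ on its chain. Then $a'$ reaches $b'$ in $D[V_i]$. By induction, the total number of hops is at most $2(4k+1)+(2t-1)(4k+1)+1$. ∎

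Applying Lemma 8 to every window from Lemma 7 proves Theorem 1 for planar digraphs.

### 4.3 The Oracle

**Lemma 9.** *Let $D$ be a $K_t$-minor-free digraph on $m\le n$ vertices with a $(t,c)$-chain partition. Then $D$ has a reachability oracle of $O_{t,c}(m)$ words with query time $O_{t,c}(1)$.*

*Proof.* Constants in this proof may depend on $t$ and $c$. Apply Lemma 3 to the quotient, and let $B_x$ be the union of the parts in the bag of node $x$. This gives a tree decomposition of $D$ of depth $O(\log n)$, in which each $B_x$ consists of $O(1)$ whole chains of the chain partition.

The *home* of a vertex $u$ is the highest node whose bag contains $u$, and $\operatorname{dep}(u)$ is the depth of that node. We say that $u$ is *below* $x$ if its home is a proper descendant of $x$. Every neighbor of such a vertex is below $x$ or belongs to $B_x$.

**Queries inside a bag.** Each vertex stores its home, its chain and its position on that chain. For each chain in the bag of its home, it also stores the first vertex it reaches and the last vertex that reaches it. This takes $O(1)$ words per vertex.

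Suppose that $z$ and $z'$ share a bag. Then both lie in the bag of the deeper of their two homes. So we can decide $z\preceq z'$ in constant time by comparing two positions on one chain.

**Covers.** Let $u$ be below $x$ or in $B_x$. An *out-cover* of $u$ at $x$ is a set $Z\subseteq B_x$ of vertices reachable from $u$, such that every vertex of $B_x$ reachable from $u$ is reachable from a member of $Z$. *In-covers* are defined by reversing all arcs.

For a query $(u,v)$, let $x$ be the lowest common ancestor of the two homes. Every path from $u$ to $v$ meets $B_x$. Hence $u\preceq v$ if and only if $z\preceq z'$ for some $z$ in an out-cover of $u$ at $x$ and some $z'$ in an in-cover of $v$ at $x$. It remains to produce covers of constant size in constant time. By symmetry, we treat only out-covers.

If $u\in B_x$, then $\{u\}$ is an out-cover. If $u$ is below $x$, its *canonical cover* contains, for each chain of $B_x$, the first vertex $z$ that $u$ reaches by a path whose other vertices are all below $x$, if there is such a vertex. Fix one such path and call it the *witness* of $z$. Considering the first vertex of $B_x$ on any path from $u$ shows that this is an out-cover.

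Covers compose by the following rule, which is immediate from the definition.

> $(\ast)$ Let $Z$ be a set of vertices reachable from $u$, each below $x$ or in $B_x$. Suppose that every vertex of $B_x$ reachable from $u$ is reachable from $Z$. Then the union of out-covers at $x$ of the members of $Z$ is an out-cover of $u$ at $x$.

**The stored data.** Let $X$ consist of the set from Lemma 4 with $s=\log^2n$, together with all vertices of degree greater than $\log n$. Then $|X|=O(m/\log n)$. Every vertex of $X$ stores its canonical covers at all proper ancestors of its home, indexed by depth. This takes $O(m)$ words in total.

For each component $K$ of $D-X$, store an array listing $K\cup N(K)$, and let each vertex of $K$ point to it. The arrays have total length $O(m)$ and individual length $O(\log^3n)$. Thus an index into one array takes $O(\log\log n)$ bits.

Set $\sigma=\lceil\sqrt{\log n}\,\rceil$. For $u\notin X$, define
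$$J(u)=\{\,0\le j<\operatorname{dep}(u)\;:\;\sigma\mid j\ \text{ or }\ j\ge\operatorname{dep}(u)-\sigma\,\}.$$
These are the links of our two-hop emulator, and $|J(u)|=O(\sqrt{\log n})$.

For $j\in J(u)$, let $x$ be the ancestor at depth $j$ of the home of $u$. For each $z$ in the canonical cover of $u$ at $x$, let $p_z$ be the first vertex of its witness that lies in $X$, or $z$ itself if there is none. The vertex $p_z$ appears in the array of the component of $u$, and $u$ stores its index.

These indices take $O(\sqrt{\log n}\log\log n)=O(\log n)$ bits. We pack them in fixed-length fields of $O(1)$ words. The total space is $O(m)$.

**Recovering a cover.** Let $u$ be below $x$, and let $j$ be the depth of $x$. If $u\in X$, its cover is stored explicitly.

Suppose next that $u\notin X$ and $j\in J(u)$. Decode the vertices $p_z$. If $\operatorname{dep}(p_z)\le j$, then $p_z=z\in B_x$. Otherwise $p_z$ is a vertex of $X$ below $x$, and its cover at $x$ is stored. Since $u\preceq p_z\preceq z$, rule $(\ast)$ gives an out-cover of $u$ of constant size.

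Finally, suppose that $u\notin X$ and $j\notin J(u)$. Let $j'$ be the smallest multiple of $\sigma$ above $j$. Then $j'<j+\sigma<\operatorname{dep}(u)$, so $j'\in J(u)$. Let $y$ be the ancestor at depth $j'$ of the home of $u$, and recover an out-cover $Z$ of $u$ at $y$.

Every path from $u$ to $B_x$ meets $B_y$, so $Z$ satisfies the hypothesis of $(\ast)$ at $x$. Consider $z\in Z$. If $\operatorname{dep}(z)\le j$, then $z\in B_x$. Otherwise $z$ is below $x$ and $j<\operatorname{dep}(z)\le j'$, so $z\in X$ or $j\in J(z)$. In each case we obtain a cover of $z$ at $x$ in constant time, and $(\ast)$ finishes the proof. ∎

To answer a query in a windowed digraph, we ask the at most three windows that contain both vertices. With Lemma 7, this proves Theorem 2 for planar digraphs.

## 5 Additional Notation and Preliminaries

**Vortices.** An *$h$-vortex graph* is a union of a graph $F_0$, embedded in a surface of Euler genus at most $h$, and at most $h$ pairwise disjoint graphs called *vortices*.

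Each vortex has its own closed disc in the surface, and the discs are disjoint. The disc meets the drawing of $F_0$ exactly in the vertices $x_1,\dots,x_q$ shared by $F_0$ and the vortex. These *perimeter* vertices appear in this order on the boundary of the disc. The vortex has a path decomposition $Z_1,\dots,Z_q$ with $x_j\in Z_j$ and $|Z_j|\le h$.

Every $h$-vortex graph is $K_t$-minor-free for some $t=O_h(1)$ [JW13].

**Torsos.** The *adhesion sets* of a tree decomposition are the intersections of adjacent bags. The *torso* of a node is the graph induced by its bag, with the adhesion set of each incident tree edge made into a clique.

**Theorem 4 (Robertson and Seymour [RS03]).** *For every $r$ there is an $h$ such that every $K_r$-minor-free graph has a tree decomposition with adhesion sets of size at most $h$, in which every torso becomes an $h$-vortex graph after deleting at most $h$ vertices, called apices.*

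Contracting a tree edge whose one bag contains the other does not change the larger torso. We may therefore assume that there are at most $n$ nodes, and that the bags have total size at most $(h+1)n$.

## 6 Minor-Free Digraphs (Proofs of Theorems 1 and 2)

### 6.1 Digraphs with Vortices

**Lemma 10.** *If the underlying graph of $D$ is a spanning subgraph of an $h$-vortex graph $F$, then $D$ is $(t,c)$-windowed for some $t,c=O_h(1)$.*

*Proof.* For every vortex, add to $F$ the edges $x_jx_{j+1}$ and all edges inside each $Z_j$. Each vortex is now connected. We treat the components of $F$ separately. A component without a vortex is handled as in Lemma 7, using Lemma 1 with $g=h$.

For any other component, apply Lemma 5 with $R$ the set of all its vortex vertices. Every forest edge has an endpoint outside the vortices, so it belongs to $F_0$.

Build a graph $F'$ from the part of $F_0$ in this component. Inside each disc, draw the path $x_1\cdots x_q$ and a new *hub* adjacent to all of its vertices. Join one hub to each of the others. Each joining edge raises the Euler genus by at most two, so $F'$ has Euler genus at most $3h$. The forest edges and the edges at the hubs form a spanning tree of $F'$, which we root at the chosen hub.

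Lemma 1 gives a tree decomposition of $F'$ whose bags are covered by $6h+3$ root paths. Each root path contains at most one perimeter vertex. Delete the hubs, and add $Z_j$ to every bag containing $x_j$.

The result is a tree decomposition of the component. Indeed, every edge is covered. Moreover, for a vortex vertex $v$, the vertices $x_j$ with $v\in Z_j$ form a path in $F'$, so the bags containing $v$ form a subtree.

Each bag has at most $h(6h+3)$ vertices in $L_0$, which we regard as one-vertex chains. It meets every other layer in at most $6h+3$ chains. Let the windows be induced in $D$ by three consecutive layers, and apply Lemma 6 to each. ∎

### 6.2 From Torsos to the Whole Digraph

Let $G$ be $K_r$-minor-free. Root the decomposition of Theorem 4, and denote its bags by $B_x$. For a non-root node $x$, let $A_x$ be its adhesion set with its parent. Let $\tau(u)$ be the highest node whose bag contains $u$.

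Define a digraph $D_x$ on $B_x$ with an arc $(u,v)$ whenever $uv$ is an edge of the torso and $u\preceq_Gv$. A path of $G$ that leaves $B_x$ returns through the same adhesion set. Hence $D_x$ and $G$ have the same reachability relation on $B_x$. By Lemma 10, $D_x$ minus its apices is $(t,c)$-windowed with $t,c=O_r(1)$. Therefore:

**Observation 1.** *For $a,b\in B_x$, we have $a\preceq_Gb$ if and only if $a\preceq_G z\preceq_G b$ for an apex $z$ of $x$, or $a$ reaches $b$ inside a window of $x$. The windows of all nodes have $O_r(n)$ vertices in total.*

Let $I_y$ be the set of vertices $u$ such that $\tau(u)$ lies in the subtree of $y$. These sets grow as $y$ moves towards the root, and $N(I_y)\subseteq A_y$. This gives:

**Observation 2.** *Let $y'$ be a non-root ancestor of $\tau(u)$, possibly $\tau(u)$ itself. Let $P$ be a directed path from $u$ to a vertex outside $I_{y'}$. For each node $y$ from $\tau(u)$ up to $y'$, the first vertex $a_y$ of $P$ outside $I_y$ belongs to $A_y$. These vertices occur on $P$ in the order of their nodes, possibly with repetitions.*

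Given $u$ and $v$, let $x$ be the lowest common ancestor of $\tau(u)$ and $\tau(v)$. If $\tau(u)=x$, set $S_u=\{u\}$. Otherwise, let $x_u$ be the child of $x$ towards $\tau(u)$, and let $S_u$ be the set of vertices of $A_{x_u}$ that $u$ reaches. Define $S_v$ symmetrically, using the vertices that reach $v$. Both sets lie in $B_x$. Applying Observation 2 to a path from $u$ to $v$, and its mirror image to the remainder of that path, gives
$$u\preceq_Gv\iff a\preceq_Gb\ \text{ for some }a\in S_u,\ b\in S_v.\tag{2}$$

*Proof of Theorem 1.* Add the following shortcuts, in each direction in which reachability holds.

1. Add the shortcuts of Lemma 8 in every window. Join every vertex of $B_x$ to the apices of $x$, for every $x$.
2. Join every vertex $u$ with non-root $\tau(u)$ to the vertices of $A_{\tau(u)}$.
3. Apply Theorem 3 to the positive depths of the tree, with $w_j$ the number of nodes at depth $j$. For each link $j\to i$ and each node $y$ at depth $j$, join all of $A_y$ to all of $A_{y'}$, where $y'$ is the ancestor of $y$ at depth $i$.

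These steps add $O_r(\Lambda n)$, $O_r(n)$ and at most $2h^2\Lambda n$ shortcuts, respectively.

Let $u\preceq_Gv$, and take $a$ and $b$ from (2). If $a\ne u$, apply Observation 2 to a path from $u$ to $a$, with $y'=x_u$. One shortcut leads from $u$ to $a_{\tau(u)}$. At most $4k+1$ more, following the links, lead to $a_{x_u}$. This vertex lies in $B_x$ and reaches $a$.

Symmetrically, at most $4k+2$ shortcuts lead to $v$ from a vertex of $B_x$ reachable from $b$. By Observation 1 and Lemma 8, the two vertices of $B_x$ are joined by $O_r(k)$ shortcuts.

Since $\Lambda=O(\lambda_k(n))$, the first assertion follows. Taking $k=\alpha(n)$ gives the second. ∎

*Proof of Theorem 2.* Store the oracle of Lemma 9 for every window. For each $x$ and each $a\in B_x$, keep a record with its names in the windows of $x$ and its reachability to and from the apices of $x$. By Observation 1, two records of the same node suffice to decide $a\preceq_Gb$ in constant time.

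Each vertex $u$ points to its record at $\tau(u)$ and stores its reachability to and from $A_{\tau(u)}$. Each non-root node $y$ points to the records of $A_y$ at its parent.

It remains to compute $S_u$, as $S_v$ is symmetric. Take a centroid decomposition of the tree. For each of the $O(\log n)$ centroid ancestors $z$ of a node $y$, including $y$ itself, store the two Boolean reachability matrices between $A_y$ and $A_z$. Here the root has an empty adhesion set. This takes $O(h^2\log n)$ bits, or $O_r(1)$ words, per node.

At query time, find $x$ and $x_u$ by ancestor queries. The lowest common centroid ancestor $z$ of $\tau(u)$ and $x_u$ lies on the tree path between them. By Observation 2, a path from $u$ to $A_{x_u}$ visits $A_{\tau(u)}$ and then $A_z$. So $S_u$ is the Boolean product of the vector stored at $u$ with two stored matrices.

Finally, we test the at most $h^2$ pairs in (2). The space is $O_r(n)$ words and the query time is $O_r(1)$. ∎

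**Remark 1.** The decomposition of Theorem 4 can be computed in polynomial time for fixed $r$ [DHK05]. In Lemma 6, a set meets all members of $\mathcal F$ exactly when its removal from $C$ leaves no component in $\mathcal F$. This can be tested directly, so the bottom-up greedy proof of Lemma 2 and the choice of $Y$ take polynomial time. All other steps are polynomial given the transitive closure.
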